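\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,mathtools}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\mc}{\mathcal}
\newcommand{\bx}{\mathbf x}
\newcommand{\bxi}{\boldsymbol\xi}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\vol}{vol}

\title[Growth of $L^p$ norms via focused beams]{Growth of $L^p$ norms for eigenfunctions through the critical exponent: an application of focused beams}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Canzani and Galkowski gave dynamical conditions under which Sogge's $L^p$ bounds for Laplace eigenfunctions improve when $p$ exceeds the critical exponent $p_c$. We prove their main estimate with the optimal power of the volume of looping directions, and we extend the dynamical theory to all $p>2$. If along every geodesic the differential of the exponential map has exponentially growing norm, we obtain the optimal gain $1/\sqrt{\log\lambda}$ for every $p>2$, including $p_c$. Conjugate points are allowed. We also determine when Sogge's bounds are attained in shrinking spectral windows. For $2<p<p_c$ this happens if and only if there is a linearly stable closed geodesic. For $p=p_c$ it happens if and only if there is a stable or a focal closed geodesic, or the $L^\infty$ bound is attained.
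\end{abstract}
\maketitle

\section{Introduction}

Let $(M,g)$ be a smooth compact Riemannian manifold without boundary, of dimension $n\ge2$. Put $m=n-1$, $Q=\sqrt{-\Delta_g}$, and
\[
\Pi_{\lambda,T}=\mathbf 1_{[\lambda-1/T,\,\lambda+1/T]}(Q).
\]
Sogge \cite{So88} proved that, with $p_c=\frac{2(n+1)}{n-1}$,
\begin{equation}\label{e:sogge}
\|\Pi_{\lambda,1}\|_{L^2\to L^p}\le C\lambda^{\delta(p)},\qquad
\delta(p)=\begin{cases}\frac m2-\frac np,& p_c\le p\le\infty,\\[2pt] \frac m4-\frac m{2p},&2\le p\le p_c.\end{cases}
\end{equation}
This article asks how the geodesic flow governs improvements of \eqref{e:sogge} as $T\to\infty$.

For $p>p_c$, Hassell--Tacy \cite{HT} gained a factor $(\log\lambda)^{-1/2}$ in non-positive curvature, and Canzani--Galkowski \cite{CG} replaced the curvature assumption by a dynamical one. For $p\le p_c$, logarithmic gains in non-positive curvature are due to Blair--Sogge (see \cite{BS19}), and the sharp powers to Huang--Sogge \cite{HS}. Zhang \cite{Zh} has recently found the sharp powers for products, manifolds without conjugate points, and Anosov flows. Blair \cite{Bl} obtained gains for $p<p_c$ from growth of the linearized flow, and left open the problem of finding such conditions at $p_c$.

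We use the semiclassical notation $h=\lambda^{-1}$, $P=-h^2\Delta_g-1$, and
\[
\|u\|_{p,T}:=\|u\|_{L^2}+\tfrac Th\|Pu\|_{H_h^{\frac{n-3}2-\frac np}} .
\]
For $\rho\in S^*M$, the normal Jacobi fields along the geodesic issued from $\rho$ define a symplectic map
\[
\mc J_t(\rho)=\begin{pmatrix}A_t&B_t\\ C_t&D_t\end{pmatrix}:\ (J(0),J'(0))\mapsto (J(t),J'(t)).
\]
Thus $B_t$ is the normal part of the differential of $\xi\mapsto\exp_x(t\xi)$. It vanishes exactly at maximally conjugate points. Our first result follows from the general estimates below.

\begin{theorem}\label{t:log}
Suppose that there are $a,t_0>0$ with
\begin{equation}\label{e:growth}
\|B_t(\rho)\|\ge e^{at},\qquad t\ge t_0,\quad \rho\in S^*M .
\end{equation}
Then for every $2<p\le\infty$, all small $h$ and all $u\in\mc D'(M)$,
\[
\|u\|_{L^p(M)}\le \frac{Ch^{-\delta(p)}}{\sqrt{\log h^{-1}}}\,\|u\|_{p,\log h^{-1}} .
\]
For $2<p<p_c$ it suffices to assume \eqref{e:growth} with $\mc J_t$ in place of $B_t$.
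\end{theorem}

This is the conclusion of \cite[Theorem 1]{CG}, now for all $p>2$. The rate cannot be improved on any manifold, because \eqref{e:sogge} is always sharp (see \cite{HS}). The hypothesis asks for only one growing Jacobi field.

For example, \eqref{e:growth} holds on compact locally symmetric spaces of non-compact type and any rank, since there the Jacobi operator is parallel with uniformly negative trace. The condition on $\mc J_t$ holds for all partially hyperbolic flows, some of which have conjugate points \cite{CP,JPR}. Such a flow also satisfies \eqref{e:growth} if its strong bundles $E^s,E^u$ meet the vertical space trivially, as in the Anosov case \cite{Kl}. Indeed, the vertical space is Lagrangian, so it does not lie in $E^s\oplus E^c$, the symplectic complement of $E^s$. Some vertical vector therefore grows and aligns with $E^u$. To our knowledge the optimal rate for $p\le p_c$ was previously known only for Anosov flows \cite{HS,Zh}.

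The next theorem makes no assumption on $(M,g)$. We say that \emph{$L^p$ is saturated} if there are $\lambda_j,T_j\to\infty$ and $L^2$-normalized functions $u_j=\Pi_{\lambda_j,T_j}u_j$ with $\|u_j\|_{L^p}\ge c\lambda_j^{\delta(p)}$. If $L^p$ is not saturated, then normalized eigenfunctions are $o(\lambda^{\delta(p)})$ in $L^p$.

\begin{definition}
A closed geodesic is \emph{stable} if all its normal Jacobi fields are bounded on $\R$. It is \emph{focal} if, for some choice of initial point and some period $L>0$, all normal Jacobi fields with $J(0)=0$ satisfy $J(L)=0$ and are bounded on $\R$.
\end{definition}

\begin{theorem}\label{t:iff}
Let $(M,g)$ be any smooth compact manifold without boundary.
\begin{enumerate}
\item For $2<p<p_c$, $L^p$ is saturated if and only if there is a stable closed geodesic.
\item $L^{p_c}$ is saturated if and only if there is a stable closed geodesic, or there is a focal closed geodesic, or $L^\infty$ is saturated.
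\end{enumerate}
\end{theorem}

Quasimodes on elliptic closed geodesics are classical \cite{Ra}. The necessity of a stable closed geodesic was suggested by Sogge \cite{So11}, who also asked for a necessary and sufficient condition at $p_c$ \cite{So17b}. For $p>p_c$, interpolation and Bernstein's inequality show that $L^p$ is saturated exactly when $L^\infty$ is. Sogge--Zelditch \cite{SZ16} characterized the latter dynamically for real analytic metrics. For these metrics Theorem~\ref{t:iff} thus completes a dynamical description for all $p>2$. For smooth metrics, $L^\infty$ is not saturated if the looping directions at each point have measure zero \cite{SZ02}. We do not obtain a dynamical characterization of $L^\infty$ saturation in the smooth category.

We turn to the general quantitative bounds. Let $\varphi_t$ be the Hamiltonian flow of $|\xi|_g$, let $\pi:T^*M\to M$ be the projection, and let $d$ denote the Riemannian or Sasaki distance. As in \cite{CG}, let $\Lambda_{\max}$ be the maximal expansion rate of $\varphi_t$, replaced by a positive number if it vanishes, and put $T_e(h)=\frac{\log h^{-1}}{2\Lambda_{\max}}$. Given $R,t_0,T$ and $U\subset M$, define
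\begin{gather*}
\mc L(x,y)=\big\{\xi\in S^*_xM:\ \exists\,\rho\in S^*M,\ t\in[t_0,T]\text{ with } d(\rho,(x,\xi))<R,\ d(\pi\varphi_t\rho,y)<R\big\},\\
\mu=\sup_{x,y\in U}\vol\mc L(x,y).
\end{gather*}

\begin{theorem}\label{t:high}
Let $p_c<p\le\infty$ and $0<\delta_0<\frac12$. There are $C,h_0>0$ such that for all $0<h<h_0$, $h^{\delta_0}\le R\le1$, $1\le t_0\le T\le(1-2\delta_0)T_e(h)$, measurable $U\subset M$, and $u\in\mc D'(M)$,
\begin{equation}\label{e:high}
\|u\|_{L^p(U)}\le Ch^{-\delta(p)}\Big(\sqrt{t_0/T}+\mu^{\frac12(1-\frac{p_c}p)}\Big)\|u\|_{p,T}.
\end{equation}
In every dimension there is a smooth metric on $S^n$ for which, for each $p>p_c$, this statement fails with any larger power of $\mu$.
\end{theorem}

In \cite[Theorem 3]{CG} the second term is $(\sup|\mc B_{x_1,x_2}|R^{m})^{\frac1{6+\e_0}(1-\frac{p_c}p)}$, where $\mc B_{x_1,x_2}$ indexes the looping tubes over $x_1$ in a cover of $S^*M$ by tubes of radius $R$. We have $\mu\le C\sup|\mc B_{x_1,x_2}|R^m$. Indeed, the covector $\rho$ in the definition of $\mc L(x_1,x_2)$ lies in a tube over $x_1$, this tube must be looping, and the $R$-neighborhood of a tube meets $S_{x_1}^*M$ in a set of volume $O(R^m)$. So Theorem~\ref{t:high} contains that result and replaces $\frac1{6+\e_0}$ by $\frac12$. The example showing optimality uses a ball $U$ that shrinks with $h$.

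For the remaining exponents, define
\[
\beta_p(t)=1+\inf_{\rho\in S^*M,\ |s-t|\le1}\begin{cases}\|\mc J_s(\rho)\|,&2<p<p_c,\\ \|B_s(\rho)\|,&p=p_c.\end{cases}
\]
These functions are even, since $\mc J_{-s}(\varphi_s\rho)=\mc J_s(\rho)^{-1}$ and $\mc J_s$ is symplectic.

\begin{theorem}\label{t:low}
Let $2<p\le p_c$. There are $\sigma,c,C>0$ such that for small $h$, $1\le T\le c\log h^{-1}$ and $u\in\mc D'(M)$,
\[
\|u\|_{L^p(M)}\le Ch^{-\delta(p)}\Big(\frac1T\int_0^T\beta_p(t)^{-\sigma}dt\Big)^{\frac12}\|u\|_{p,T}.
\]
\end{theorem}

We do not determine the best $\sigma$. When $\beta_p$ grows only polynomially, the explicit exponents of \cite{Bl,HS,Zh} may be better in the cases those papers treat.

\subsection{Discussion of the proofs}
Theorem~\ref{t:high} follows from the $TT^*$ and interpolation scheme of \cite{HT}, which is also used in \cite{Zh}. We separate the looping directions, as in \cite{SZ02,CG}, at \emph{both} ends of the kernel. No second microlocalization is needed.

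The other theorems rest on two propositions. The first says that a function which nearly attains \eqref{e:sogge} for some $p\le p_c$ correlates with a single \emph{beam}, that is, a spherical wave cut off to a cone of aperture $\theta\in[h^{1/2},1]$. This is a variable coefficient version of the refined Strichartz and Stein--Tomas inequalities \cite{BV,FLS}. Its subcritical case is a variant of the Kakeya--Nikodym estimates of Blair--Sogge \cite{BS15}, and we follow their use of Lee's bilinear theorem \cite{Lee} and of the Whitney decomposition of \cite{TVV}. To reach $p_c$ without losing $h^{-\e}$, we localize each level set to a ball and rescale. The localization adapts an argument of Bourgain used in \cite{So17a}.

The second proposition is an uncertainty principle. It bounds the overlap of a propagated beam with another beam in terms of $\mc J_t$. The use of uncertainty between flow-outs of points is inspired by \cite{CG}, although our proof needs only commutators. Applying the first proposition twice turns this overlap bound into an $L^{p'}\to L^p$ dispersive estimate. Small powers lost along the way are harmless under \eqref{e:growth}, which is why Theorem~\ref{t:log} is sharp.

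\subsection{Outline of the paper}
Section~\ref{s:beams} defines beams and states the two propositions. Section~\ref{s:high} proves Theorem~\ref{t:high}, and Section~\ref{s:low} proves Theorems~\ref{t:log}, \ref{t:iff} and~\ref{t:low}. The propositions are proved in Sections~\ref{s:refined} and~\ref{s:uncertainty}.

\section{Windows and beams}\label{s:beams}

Write $W(t)=e^{-it(Q-\lambda)}$, and let $\Op$ be a semiclassical quantization sending real symbols to self-adjoint operators. An unlabeled norm is the $L^2$ norm. The letter $N$ denotes a large fixed integer. The letter $E$ denotes a quantity $Ce^{C|t|}$, whose constants may change from line to line. For $c$ supported in $\{\frac12\le|\xi|_g\le2\}$, each $C^k$ norm of $c\circ\varphi_t$ is at most $E\|c\|_{C^k}$. Duhamel's formula then gives Egorov's theorem in the form
\begin{equation}\label{e:egorov}
W(-t)\Op(c)W(t)=\Op(c\circ\varphi_t)+O\big(hE\|c\|_{C^N}\big)_{L^2\to L^2}.
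\end{equation}
We also use Bernstein's inequality: if $u$ has spectrum in $[0,2\lambda]$, then
\begin{equation}\label{e:bern}
\lambda^{-\delta(p_2)}\|u\|_{L^{p_2}}\le C\lambda^{-\delta(p_1)}\|u\|_{L^{p_1}},\qquad p_c\le p_1\le p_2\le\infty.
\end{equation}

\begin{lemma}\label{l:window}
Let $T\ge1$ and $K\ge T^{-1/2}$. If $\|\Pi_{\lambda',T}\|_{L^2\to L^p(U)}\le K\lambda^{\delta(p)}$ for all $\lambda'\in[\lambda/2,2\lambda]$, then $\|u\|_{L^p(U)}\le CK\lambda^{\delta(p)}\|u\|_{p,T}$.
\end{lemma}
\begin{proof}
Split $[\lambda/2,2\lambda]$ into intervals $I_k$ contained in $\lambda+[k,k+1]/T$. For $|k|\ge2$ we have $|P|\ge ch|k|/T$ on the range of $\mathbf 1_{I_k}(Q)$. Hence $\sum_k\|\mathbf 1_{I_k}(Q)u\|\le C\|u\|_{p,T}$ by Cauchy--Schwarz. On the rest of the spectrum $P$ is elliptic, and Sobolev embedding bounds the corresponding part of $u$ in $L^p$ by
\[
Ch^{-n(\frac12-\frac1p)}\|Pu\|_{H_h^{\frac{n-3}2-\frac np}}.
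\]
This suffices, since $n(\frac12-\frac1p)\le\delta(p)+\frac12$ and $KT\ge1$.
\end{proof}

Fix $\tau>0$ much smaller than $1$ and the injectivity radius. Choose $0\le\chi\in C_c^\infty((\tau/2,\tau))$ with integral $1$, and set
\[
\chi_\lambda=\int\chi(s)W(s)\,ds,\qquad \mc X=\chi_\lambda\chi_\lambda^*.
\]
These are functions of $Q$, and $|\chi_\lambda|\ge\frac12$ on the range of $\Pi_{\lambda,1}$. By \cite[Lemma 5.1.3]{SoB},
\begin{equation}\label{e:kernel}
\chi_\lambda(x,y)=\lambda^{m/2}e^{i\lambda d(x,y)}a(x,y)+O(h^\infty),
\end{equation}
where $a$ is bounded in $C^\infty$ and supported in $\{\tau/4<d(x,y)<2\tau\}$. We also have
\begin{equation}\label{e:known}
\|\chi_\lambda\|_{L^2\to L^p}\le C\lambda^{\delta(p)},\quad
\|\chi_\lambda\|_{L^2\to L^{p_c,2}}\le C\lambda^{1/p_c},\quad
|\mc X^2(x,y)|\le C\Big(\frac\lambda{d(x,y)}\Big)^{m/2}.
\end{equation}
The first bound follows from \eqref{e:sogge}, the second from its Lorentz space refinement by Bak--Seeger \cite{BaSe}, and the third from the short time wave parametrix \cite{SoB}.

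Fix an even function $\varrho\ge0$ with $\varrho\ge1$ on $[-1,1]$ and $\hat\varrho\in C_c^\infty((-\frac12,\frac12))$. If $\mc Y$ is $\chi_\lambda$ or $\mc X$, then $\Pi_{\lambda,T}\le C\mc Y^*\varrho(T(Q-\lambda))\mc Y$. By duality,
\begin{equation}\label{e:TT}
\|\Pi_{\lambda,T}\|^2_{L^2\to L^p(U)}\le C\Big\|\frac1T\int\hat\varrho(t/T)\,\mc Y^*W(t)\mc Y\,dt\Big\|_{L^{p'}(U)\to L^p(U)} .
\end{equation}

Use a partition of unity to split $a$ into finitely many pieces $a_{X,Y}$ supported in $X\times Y$, where $X,Y$ are balls of a fixed radius $\e_0\ll\tau$. For each piece take Fermi coordinates $(z',z_n)$ along the geodesic from the center of $Y$, taken as origin, through the center of $X$. Write points of $Y$ as $(\omega,s)\in\R^m\times\R$, and let $\Omega$ be the ball $|\omega|<2\e_0$. Put
\[
Z=\{|z'|<C\e_0,\ \tau/8<z_n<5\tau/2\}\supset X,\qquad \phi_s(z,\omega)=d(z,(\omega,s)).
\]
Here $C$ is so large that the geodesic rays from $Y$ through $X$ stay in $|z'|<C\e_0/2$ up to $z_n=5\tau/2$.

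\begin{definition}
A \emph{$\theta$-bump} is a smooth function $\psi$ on $\R^m$, supported in a ball of radius $\theta$, with $|\psi|+\theta|\nabla\psi|\le\theta^{-m/2}$. For $h^{1/2}\le\theta\le1$, a \emph{$\theta$-beam} focused at $x_0\in X$ is a function
\begin{equation}\label{e:beam}
\Phi(z)=\lambda^{m/2}\int e^{i\lambda(\phi_s(z,\omega)-\phi_s(x_0,\omega))}b(z,\omega)\psi(\omega)\,d\omega,
\end{equation}
where $\psi$ is a $\theta$-bump and $b$ lies in a fixed bounded subset of $C_c^\infty(Z\times\Omega)$. We choose a point $\omega_0\in\supp\psi$ in the projection of $\supp b$, and call $(x_0,\partial_z\phi_s(x_0,\omega_0))\in S^*M$ the \emph{center} of $\Phi$.
\end{definition}

H\"ormander's $L^2$ estimate \cite{Ho} gives $\|\Phi\|\le C$. Define
\[
\mc B_\theta(v)=h+\sup\{|\langle v,\Phi\rangle|:\ \Phi\text{ is a $\theta$-beam}\}.
\]

\begin{proposition}\label{p:inverse}
Let $2<p\le p_c$. There are $\sigma\in(0,1)$ and $C>0$ such that the following holds for $\|v\|\le1$ and $u=\mc Xv$.
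\begin{enumerate}
\item If $p<p_c$, then $\|u\|_{L^p}\le C\lambda^{\delta(p)}\mc B_{h^{1/2}}(v)^\sigma$.
\item If $\theta_*\ge h^{1/2}$ and $\|u\|_{L^\infty}\le(\lambda\theta_*)^{m/2}$, then
\[
\|u\|_{L^{p_c}}\le C\lambda^{1/p_c}\sup_{h^{1/2}\le\theta\le\min(1,\theta_*)}\mc B_\theta(v)^\sigma .
\]
\end{enumerate}
\end{proposition}
By \eqref{e:known}, one may always take $\theta_*$ to be a large constant.

\begin{proposition}\label{p:overlap}
\begin{enumerate}
\item Let $\Phi,\Phi'$ be beams, both of aperture $h^{1/2}$ if $p<p_c$, and of any apertures if $p=p_c$. Then for $t\in\R$,
\[
|\langle W(t)\Phi',\Phi\rangle|\le C\beta_p(t)^{-1/6}+Eh^{1/24}.
\]
\item Let $h_j\to0$, and let $\Phi_j$ be $\theta_j$-beams with centers $\rho_j\to\rho$. Assume that $\theta_j\to0$ and $\theta_j^2/h_j\to r\in[1,\infty]$. Suppose that $\limsup_j|\langle W(t)\Phi_j,\Phi_j\rangle|\ge\e>0$ for some fixed $t$. Then $\varphi_s\rho=\rho$ for some $s$ with $|s-t|\le1$, and
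\[
\begin{cases}\|\mc J_s(\rho)\|\le Cr\e^{-6}&\text{if } r<\infty,\\
B_s(\rho)=0,\quad\|A_s(\rho)\|+\|D_s(\rho)\|\le C\e^{-6}&\text{if } r=\infty,\end{cases}
\]
with $C$ independent of $t$.
\end{enumerate}
\end{proposition}

\section{Proof of Theorem~\ref{t:high}}\label{s:high}

\subsection{The upper bound}
Take $\mc Y=\chi_\lambda$ in \eqref{e:TT}. Split $T^{-1}\int\hat\varrho(t/T)W(t)\,dt$ as $F_0+F_++F_+^*$, according to whether $|t|\le2t_0$, $t>2t_0$ or $t<-2t_0$. On $L^2$ we have $\|F_0\|\le Ct_0/T$ and $\|F_+\|\le C$. By \eqref{e:known},
\begin{equation}\label{e:F}
\|\chi_\lambda^*F_0\chi_\lambda\|_{L^{p'}\to L^p}\le C\tfrac{t_0}T\lambda^{2\delta(p)},\qquad
\|\chi_\lambda^*F_+\chi_\lambda\|_{L^{p_c'}\to L^{p_c}}\le C\lambda^{2\delta(p_c)}.
\end{equation}
We claim that
\begin{equation}\label{e:claim}
|\chi_\lambda^*F_+\chi_\lambda(y,x)|\le C\lambda^m(\mu+h),\qquad x,y\in U.
\end{equation}
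Granting this, Riesz--Thorin bounds the norm of $\chi_\lambda^*F_+\chi_\lambda:L^{p'}(U)\to L^p(U)$ by $C\lambda^{2\delta(p)}(\mu+h)^{1-p_c/p}$. Since $h^{1-p_c/p}\le C/T$, we get
\[
\|\Pi_{\lambda,T}\|^2_{L^2\to L^p(U)}\le C\lambda^{2\delta(p)}\big(t_0/T+\mu^{1-p_c/p}\big).
\]
The argument applies equally to any $\lambda'\in[\lambda/2,2\lambda]$, so Lemma~\ref{l:window} gives \eqref{e:high}.

To prove \eqref{e:claim} we may assume $T>4t_0$, since otherwise $F_+=0$. The times occurring in $F_+$ then lie in $[t_0+1,T/2]$. By \eqref{e:kernel}, the kernel in question is $\lambda^m\langle F_+w_x,w_y\rangle+O(h^\infty)$, where
\[
w_x(z)=e^{i\lambda d(z,x)}a(z,x).
\]
Define $\mc L_0(x,y)$ like $\mc L(x,y)$, but with $d(\rho,(x,\xi))<R/2$. Choose $\eta\in C^\infty(S_x^*M;[0,1])$ equal to $1$ near $\mc L_0(x,y)$ and supported in $\mc L(x,y)$, with $k$-th derivatives $O(R^{-k})$. Let $\xi_z\in S^*_xM$ be the direction from $x$ to $z$, and write
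\[
w_x=w_x^{\rm bad}+w_x^{\rm good},\qquad w_x^{\rm bad}(z)=\eta(\xi_z)w_x(z).
\]
Split $w_y$ in the same way, using $-\mc L_0(y,x)$ and $-\mc L(y,x)$. Both bad parts have squared $L^2$ norm at most $C\mu$.

Fix a small $\e>0$. The function $w_x^{\rm good}$ is a WKB state with amplitude in the symbol class $S_{\delta_0}$. By stationary phase, $w_x^{\rm good}=\Op(c_1)w_x^{\rm good}+O(h^\infty)$ for some $c_1\in S_{\delta_0}$ supported within $\e R$ of
\[
\{\varphi_s(x,\xi):\ \xi\notin\mc L_0(x,y),\ 0\le s\le2\tau\}.
\]
Likewise $w_y=\Op(c_2)w_y+O(h^\infty)$, with $c_2$ supported within $\e R$ of $\bigcup_{0\le s\le2\tau}\varphi_s(S_y^*M)$.

For $t\in[t_0+1,T/2]$ we have $\varphi_t(\supp c_1)\cap\supp c_2=\emptyset$. Otherwise a covector within $C\e R$ of some $(x,\xi)$, $\xi\notin\mc L_0(x,y)$, would come within $C\e R$ of $y$ at a time in $[t_0,T]$.

Since $t\le\frac12(1-2\delta_0)T_e(h)$, the symbols $c_1\circ\varphi_{-t}$ are bounded in $S_{\delta'}$ for some $\delta'<\frac12$. Egorov's theorem up to the Ehrenfest time (see \cite[Theorem 11.12]{Zw} and \cite[Proposition 3.9]{DG}) shows that, modulo $O(h^\infty)$, the operator $W(t)\Op(c_1)W(-t)$ has a symbol in $S_{\delta'}$ supported in $\varphi_t(\supp c_1)$. Hence $\langle F_+w_x^{\rm good},w_y\rangle=O(h^\infty)$. By time reversal, also $\langle F_+w_x^{\rm bad},w_y^{\rm good}\rangle=O(h^\infty)$. Finally,
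\[
|\langle F_+w_x^{\rm bad},w_y^{\rm bad}\rangle|\le\|F_+\|\,\|w_x^{\rm bad}\|\,\|w_y^{\rm bad}\|\le C\mu .
\]
This proves \eqref{e:claim}.

\subsection{Optimality of the exponent}
Write points of $S^n\subset\mathbb C\times\R^{m}$ as $(e^{i\vartheta}\cos r,\ \varsigma\sin r)$, with $\varsigma\in S^{n-2}$ and $0\le r\le\frac\pi2$. Define
\[
g=(1+w)^2dr^2+\cos^2r\,d\vartheta^2+\sin^2r\,d\varsigma^2,\qquad w=\cos^2r\,\exp(-\sin^{-2n}r).
\]
With $v=\sin^2r$, this differs from the round metric by $(2+w)e^{-v^{-n}}dv^2/(4v)$, so it is smooth. Let $x_0$ be the point $r=\vartheta=0$, and take
\[
R=h^{1/4},\quad U=B(x_0,R),\quad t_0=1,\quad T=(\log h^{-1})^{1/2},\quad\theta=(\log h^{-1})^{-1/2n}.
\]
Below, $K$ is a large constant.

\smallskip\noindent\emph{Step 1: $\mu\le C\theta^m$.}
Consider a geodesic leaving $x_0$ at angle $\alpha\in(0,\frac\pi2]$ to the circle $\{r=0\}$. It stays in a totally geodesic surface of revolution. By Clairaut's relation it crosses the circle at time intervals of length at least $\pi$, and between crossings $\vartheta$ changes by $\pm\Theta(\alpha)$, where
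\begin{gather*}
\Theta(\alpha)=2\int_0^\alpha\frac{(1+w)\cos\alpha\,dr}{\cos r\sqrt{\cos^2r-\cos^2\alpha}}=\pi+I(\sin^2\alpha)\cos\alpha,\\
I(y)=\int_0^1\frac{e^{-(ys)^{-n}}\,ds}{\sqrt{s(1-s)}}.
\end{gather*}
Let $x,y\in U$, and identify $S^*_xM$ with $S^*_{x_0}M$ by parallel transport. If $\xi\in\mc L(x,y)$, the corresponding geodesic from $x_0$ returns to within $CRe^{CT}\le h^{1/5}$ of $x_0$ at a time in $[1,T]$. If $\alpha\ge K\theta$, this time is within $h^{1/6}$ of a crossing. Therefore
\begin{equation}\label{e:res}
\operatorname{dist}(j\Theta(\alpha),2\pi\mathbb Z)\le Ch^{1/6}\qquad\text{for some }1\le j\le T.
\end{equation}
We have $I'(y)\ge ny^{-n-1}I(y)$ and $I(y)\ge ce^{-(y/2)^{-n}}$. So on $[K\theta,\frac\pi4]$,
\[
\Theta'(\alpha)\ge I(\sin^2\alpha)\sin\alpha\ge h^{1/12}.
\]
On $[\frac\pi4,\frac\pi2]$, $\Theta$ is real analytic and non-constant, so the sets $\{|\Theta-\Theta_0|\le\e\}$ have measure $O(\e^c)$ uniformly in $\Theta_0$. Thus the angles $\alpha\ge K\theta$ satisfying \eqref{e:res} have measure $O(T^2h^c)$. The directions with $\alpha\le K\theta$ have volume $O(\theta^m)$.

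\smallskip\noindent\emph{Step 2: a quasimode.}
Let $h^{-2}=l(l+m)$ with $l\in\mathbb N$. Let $\xi_0$ be a unit tangent to $\{r=0\}$ at $x_0$, and consider the spherical harmonic
\[
u(x)=\int_{\xi\in S_{x_0}M,\ |\xi-\xi_0|\le\theta/K}G_\xi(x)\,d\xi,\qquad G_\xi(x)=(x\cdot x_0+i\,x\cdot\xi)^l .
\]
For the round metric, $\langle G_\xi,G_{\xi'}\rangle=\|G_\xi\|^2\big(\frac{1+\xi\cdot\xi'}2\big)^l$ and $\|G_\xi\|^2\sim h^{m/2}$. Hence $\|u\|\sim(h\theta)^{m/2}$.

Where $r\ge2\theta/K$, $u=O(h^\infty)$ with all derivatives. Where $r\le2\theta/K$, each derivative of the difference between $g$ and the round metric is $O(h^4)$. So $\|u\|_{p,T}\le C\|u\|$.

On the box $\{r\le ch/\theta,\ |\vartheta|\le ch/\theta^2\}\subset U$ we have $|x\cdot(\xi-\xi_0)|\le Cch$. For small $c$ this gives $|G_\xi-G_{\xi_0}|\le\frac12|G_{\xi_0}|$, and so $|u|\ge c\theta^m$ there. The box has volume $\sim h^n\theta^{-n-1}$. Therefore
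\[
\|u\|_{L^p(U)}\ge ch^{-\delta(p)}(\theta^m)^{\frac12(1-\frac{p_c}p)}\|u\|_{p,T}.
\]
Since $T^{-1/2}=o(\theta^{m/2})$ and $\mu\le C\theta^m\to0$, no larger power of $\mu$ is possible in \eqref{e:high}.\qed

\section{Proof of Theorems~\ref{t:log}, \ref{t:iff} and~\ref{t:low}}\label{s:low}

\subsection{Proof of Theorems~\ref{t:low} and~\ref{t:log}}
Let $|t|\le c\log h^{-1}$. Since $\beta_p(t)\le E$, for small $c$ the right side in Proposition~\ref{p:overlap}(1) is at most $C\beta_p(t)^{-1/6}$. Below, beams have aperture $h^{1/2}$ if $p<p_c$, and any aperture if $p=p_c$.

Proposition~\ref{p:inverse}, applied to $W(-t)\Phi$, gives for each beam $\Phi$
\[
\|\mc XW(-t)\Phi\|_{L^p}\le C\lambda^{\delta(p)}\beta_p(t)^{-\sigma/6}.
\]
Now let $\|f\|_{L^{p'}}=\lambda^{-\delta(p)}$ and $v=W(t)\mc Xf$. Then $\|v\|\le C$, and
\[
|\langle v,\Phi\rangle|=|\langle f,\mc XW(-t)\Phi\rangle|\le C\beta_p(t)^{-\sigma/6}.
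\]
A second application of Proposition~\ref{p:inverse}, this time to $v$, yields the dispersive estimate
\[
\|\mc XW(t)\mc X\|_{L^{p'}\to L^p}\le C\lambda^{2\delta(p)}\beta_p(t)^{-\sigma^2/6}.
\]
Insert this in \eqref{e:TT} with $\mc Y=\mc X$ and use Lemma~\ref{l:window}. After renaming $\sigma$, we obtain Theorem~\ref{t:low}.

Under the hypotheses of Theorem~\ref{t:log}, $\beta_p^{-\sigma}$ is integrable. So for $p\le p_c$ and $T=c\log h^{-1}$,
\[
\|\Pi_{\lambda,T}\|_{L^2\to L^p}\le C\lambda^{\delta(p)}T^{-1/2}.
\]
By \eqref{e:bern}, the case $p=p_c$ implies the same bound for $p>p_c$. Lemma~\ref{l:window} completes the proof.\qed

\subsection{Proof of Theorem~\ref{t:iff}: necessity}
Let $u_j$ saturate $L^p$. If $p=p_c$, assume that $L^\infty$ is not saturated, so that $\|u_j\|_{L^\infty}=o(\lambda_j^{m/2})$. Write $u_j=\mc Xv_j$ with $v_j=\Pi_{\lambda_j,T_j}v_j$ and $\|v_j\|\le4$.

Proposition~\ref{p:inverse} provides $\theta_j$-beams $\Phi_j$ with
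\[
|\langle v_j,\Phi_j\rangle|\ge c,\qquad\theta_j\to0,
\]
and with $\theta_j=h_j^{1/2}$ if $p<p_c$. Pass to a subsequence along which the centers converge to some $\rho$ and $\theta_j^2/h_j\to r\in[1,\infty]$. For $p<p_c$ we have $r=1$.

Fix $t_*>1$ and $K\in\mathbb N$. Since $\|W(t)v_j-v_j\|\le4|t|/T_j\to0$, for large $j$ we have
\[
\frac{c^2K^2}{64}\le\Big\|\sum_{k=1}^KW(kt_*)\Phi_j\Big\|^2\le CK+K^2\max_{1\le k<K}|\langle W(kt_*)\Phi_j,\Phi_j\rangle| .
\]
Take $K$ large, independently of $t_*$. We find $\e>0$ such that the hypothesis of Proposition~\ref{p:overlap}(2) holds for arbitrarily large $t$. So $\rho$ is periodic. Let $L$ be its least period and $\mc P=\mc J_L(\rho)$. The bounds in that proposition then hold for $\mc J_{kL}=\mc P^k$, for infinitely many $k\in\mathbb N$.

By the Jordan form, a matrix whose positive powers are bounded along a subsequence has all its positive powers bounded. If $r<\infty$, it follows that $\|\mc P^{k}\|=\|\mc P^{-k}\|$ is bounded, so the geodesic is stable.

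If $r=\infty$, consider the integers $k$ for which $\mc P^k$ preserves the vertical space $\{J(0)=0\}$. They form a non-trivial subgroup $k_0\mathbb Z$. Put $D=D_{k_0L}$. Then $D_{lk_0L}=D^l$ and $A_{lk_0L}=(D^{-l})^{\mathsf T}$, and both are bounded along a subsequence. Hence $D^l$ is bounded for $l\in\mathbb Z$, and the geodesic is focal.

\subsection{Proof of Theorem~\ref{t:iff}: sufficiency}
If $L^\infty$ is saturated, then so is $L^{p_c}$, by \eqref{e:bern}.

Suppose that $\rho_0=(x_0,\xi_0)$ generates a stable or focal closed geodesic, with $\rho_0$ and the period $L$ as in the definition. Fix a large $T$. For $r\ge1$ let
\[
\mc I=\{kL+s:\ k\in\mathbb Z,\ 0\le kL\le T-1,\ 0\le s\le1/r\}.
\]
We choose $r$ so that $2/r$ is less than the size of a Fermi chart $(x',x_n)$ along the geodesic at $x_0$, and so that
\begin{equation}\label{e:AB}
\|A_t\|+r\|B_t\|\le C_0,\qquad t\in\mc I,
\end{equation}
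with $C_0$ independent of $T$. In the stable case a fixed $r$ works. In the focal case $A_{kL}$ and $D_{kL}$ are bounded, and
\[
A_{kL+s}=A_sA_{kL}+B_sC_{kL},\qquad B_{kL+s}=B_sD_{kL},\qquad\|B_s\|\le C|s|.
\]
So any large $r\ge\max_{0\le kL\le T}\|C_{kL}\|$ works.

Let $\ell=(h/r)^{1/2}$. In normal coordinates at $x_0$, put $f=\ell^{-n/2}e^{ix\cdot\xi_0/h}f_0(x/\ell)$, where $f_0\in C_c^\infty$ is fixed and $\|f_0\|=1$. Then $f$ is microlocalized at $\rho_0$. If $c(\rho_0)=0$, Taylor's formula gives
\[
\|\Op(c)f\|\le C\ell\big(|\partial_xc(\rho_0)|+r|\partial_\xi c(\rho_0)|\big)+O_{c,r}(h).
\]
Apply this to $c=x_i'\circ\varphi_t$, cut off near $\rho_0$, for $t\in\mc I$. Its derivatives at $\rho_0$ are given by $A_t$ and $B_t$. By \eqref{e:egorov} and \eqref{e:AB}, $\|x'W(t)f\|\le C\ell$ in the chart, for $h$ small depending on $T$ and $r$. Also $W(t)f$ concentrates at $\pi\varphi_t\rho_0$. By Chebyshev's inequality there is $C_1$, independent of $T$, with
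\[
\|W(t)f\|^2_{L^2(\mc R)}\ge\tfrac12\quad(t\in\mc I),\qquad\mc R=\{|x'|\le C_1\ell,\ |x_n|\le2/r\}.
\]
Plancherel's theorem in $\lambda'$ gives
\[
\int\|\Pi_{\lambda',T}f\|^2_{L^2(\mc R)}\,d\lambda'=\frac2\pi\int\frac{\sin^2(t/T)}{t^2}\|W(t)f\|^2_{L^2(\mc R)}\,dt\ge\frac c{rT},
\]
while $\int\|\Pi_{\lambda',T}f\|^2d\lambda'=2\|f\|^2/T$. The range $\lambda'\notin[\lambda/2,2\lambda]$ contributes $O(h^\infty)$. So for some $\lambda'\in[\lambda/2,2\lambda]$, the function $u=\Pi_{\lambda',T}f$ is non-zero and satisfies $\|u\|^2_{L^2(\mc R)}\ge c\|u\|^2/r$. By H\"older's inequality, for $p\le p_c$,
\[
\|u\|_{L^p}\ge cr^{-\frac12}|\mc R|^{\frac1p-\frac12}\|u\|\ge c\,\lambda^{\delta(p)}\,r^{\frac m4-\frac{n+1}{2p}}\|u\|,
\]
with $c$ independent of $T$. In the stable case $r$ is fixed. In the focal case we take $p=p_c$, and the power of $r$ vanishes. Letting $\lambda\to\infty$ and then $T\to\infty$ proves saturation.\qed

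\section{A refined estimate for oscillatory integrals}\label{s:refined}

This section proves Proposition~\ref{p:inverse}. Fix $q$ with $\frac{2(n+2)}n<q<p_c$. Consider operators
\[
Sf(x)=\int e^{i\lambda\phi(x,\omega)}a(x,\omega)f(\omega)\,d\omega,\qquad x\in\R^n,\ \omega\in\R^m,\ \lambda\ge1,
\]
with $\phi$ real. We call a family of them \emph{admissible} if $\phi$ and $a$ are bounded in $C^\infty$, $a$ is supported in a fixed compact set, and two conditions hold uniformly on a neighborhood of $\supp a$ of fixed size:
\begin{itemize}
\item $\partial_x\partial_\omega\phi$ has rank $m$;
\item if $\nu\in\R^n$ is a unit vector with $(\nu\cdot\partial_x)\partial_\omega\phi=0$, then $(\nu\cdot\partial_x)\partial_\omega^2\phi$ is definite.
\end{itemize}
The phases $\phi_s$ of Section~\ref{s:beams} satisfy these conditions, because $\omega\mapsto\partial_x\phi_s$ parametrizes a piece of the unit cosphere. By \cite{Ho}, $\|S\|_{L^2\to L^2}\le C\lambda^{-m/2}$.

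We use the following case of Lee's theorem \cite[Theorem 1.1]{Lee}, as in \cite[Section 3]{BS15}. For $n=2$ it follows from H\"ormander's estimate applied to $f_1\otimes f_2$. Let
\begin{equation}\label{e:model}
\Psi(y,t,w)=y\cdot w+\tfrac12\langle H(t)w,w\rangle+\theta\Psi_1(y,t,w),
\end{equation}
where $H,\Psi_1$ are bounded in $C^\infty$, $H'$ is uniformly definite, and $\theta$ is small. Let $S_1,S_2$ have phase $\Psi$, frequency $\tilde\lambda\ge1$, and amplitudes in a bounded subset of $C_c^\infty$ whose $w$-supports are separated by a fixed distance. Then for every $\e>0$, uniformly in these data,
\begin{equation}\label{e:lee}
\|S_1f_1\,S_2f_2\|_{L^{q/2}}\le C_\e\tilde\lambda^{-2n/q+\e}\|f_1\|\|f_2\|.
\end{equation}

\subsection{The subcritical estimate}

\begin{lemma}\label{l:sub}
There is $\sigma\in(0,1)$ such that, uniformly on any admissible family,
\[
\|Sf\|_{L^q}\le C\lambda^{-\frac m4-\frac m{2q}}\|f\|^{1-\sigma}\mc M^\sigma,\qquad\mc M=\sup_\psi\|S(\psi f)\|_{L^\infty},
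\]
where $\psi$ ranges over the $\lambda^{-1/2}$-bumps.
\end{lemma}

\begin{proof}
Assume $\|f\|=1$, so that $\mc M\le C$. Multiplying $a$ by fixed cutoffs in $x$ and in $\omega$ increases $\mc M$ by at most a constant factor. So we may assume that $a$ has small support, and that $x=(x',t)$ with $\partial_{x'}\partial_\omega\phi$ invertible.

\smallskip\noindent\emph{Step 1: rescaling.}
Let $f_1,f_2$ be supported in $B(\omega_0,C\theta)$, at distance at least $c\theta$ from each other, where $\theta\ge\lambda^{-1/2}$ is small. We show that for some $\kappa>0$
\begin{equation}\label{e:bil}
\|Sf_1\,Sf_2\|_{L^{q/2}}\le C\lambda^{-\frac m2-\frac mq}(\lambda\theta^2)^{-\kappa}\|f_1\|\|f_2\|.
\end{equation}
Use $(z,t)=(\partial_\omega\phi(x,\omega_0),t)$ as coordinates. Put $\tilde\lambda=\lambda\theta^2$ and $\tilde f_i(w)=f_i(\omega_0+\theta w)$. On the slab $z=\theta(k+y)$, with $k\in\mathbb Z^m$ and $y$ bounded, Taylor's formula gives
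\[
\lambda\phi(x,\omega_0+\theta w)=\lambda\phi(x,\omega_0)+\tilde\lambda\big(k\cdot w+\Psi(y,t,w)\big).
\]
Here $\Psi$ has the form \eqref{e:model}, with $H(t)=\partial^2_\omega\phi(x,\omega_0)|_{z=\theta k}$. In these coordinates $\partial_t$ annihilates $\partial_\omega\phi(\cdot,\omega_0)$, so $H'$ is definite.

Insert into the amplitudes separated smooth cutoffs equal to $1$ on $\supp\tilde f_i$. Then write $\tilde f_i=\sum_{l\in\mathbb Z^m}\tilde f_{i,l}$, where $\tilde f_{i,l}$ has Fourier support in $-\tilde\lambda(l+[0,1)^m)$. If $|k-l|\ge C$, the phase in $w$ is non-stationary. In that case $\tilde f_{i,l}$ contributes $O((\tilde\lambda|k-l|)^{-N})\|\tilde f_{i,l}\|$ to the $w$-integral on the $k$-th slab.

Apply \eqref{e:lee} to the products of the remaining terms, and the trivial $L^\infty$ bound in the cross terms. The $L^{q/2}$ norm of $Sf_1\,Sf_2$ on the slab is then at most
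\[
C\theta^{2m+2m/q}\,\tilde\lambda^{-2n/q+\e}\prod_{i=1}^2\sum_l\langle k-l\rangle^{-N}\|\tilde f_{i,l}\|.
\]
Sum over $k$ by Cauchy--Schwarz, and use $\|\tilde f_i\|=\theta^{-m/2}\|f_i\|$. This gives \eqref{e:bil} with $\kappa=\frac{n+1}q-\frac m2-\e$, which is positive for small $\e$ because $q<p_c$.

\smallskip\noindent\emph{Step 2: Whitney decomposition.}
Let $K\ge1$ and $\theta=K\lambda^{-1/2}$. Write $f=\sum_{\nu\in\theta\mathbb Z^m}f_\nu$ by a smooth partition of unity at scale $\theta$, and put $u_\nu=Sf_\nu$. Each cutoff is a sum of $O(K^m)$ terms of the form $C\lambda^{-m/4}\psi$, with $\psi$ a $\lambda^{-1/2}$-bump. So
\[
|u_\nu|\le CK^m\lambda^{-m/4}\mc M.
\]
Partition the pairs $(\nu,\nu')$ into near pairs, for which $|\nu-\nu'|\le C\theta$, and products $I\times I'$ of dyadic cubes. The cubes $I,I'$ have a common side $2^k\theta$ with $k\ge2$, their distance lies between $2^k\theta$ and $C2^k\theta$, and each cube has boundedly many partners. Put
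\[
u_I=\sum_{\nu\in I}u_\nu,\qquad G_I=\Big(\sum_{\nu\in I}|u_\nu|^2\Big)^{1/2},\qquad G=\Big(\sum_\nu|u_\nu|^2\Big)^{1/2}.
\]
Expanding $|Sf|^2$ and $G^4$ gives
\[
|Sf|^2\le CG^2+\sum_{I,I'}|u_Iu_{I'}|,\qquad G^4\le CG^2\max_\nu|u_\nu|^2+\sum_{I,I'}G_I^2G_{I'}^2 .
\]
Therefore
\[
|Sf|^2\le C\big(K^m\lambda^{-m/4}\mc M\big)^2+F,\qquad F=C\sum_{I,I'}\big(|u_Iu_{I'}|+G_IG_{I'}\big).
\]
The bound \eqref{e:bil} at scale $2^k\theta$ applies to $u_Iu_{I'}$. It also applies to $G_IG_{I'}$, since $G_I\le C\,\mathbb E|S(\sum_{\nu\in I}\pm f_\nu)|$ by Khintchine's inequality. Summing over partners by Cauchy--Schwarz, and then over $k$, we get
\[
\|F\|_{L^{q/2}}\le C\lambda^{-\frac m2-\frac mq}K^{-2\kappa}.
\]
On the set where $|Sf|^2\le2F$ we use this bound. On its complement $|Sf|\le CK^m\lambda^{-m/4}\mc M$, and we interpolate with $\|Sf\|\le C\lambda^{-m/2}$. Hence
\[
\|Sf\|_{L^q}\le C\lambda^{-\frac m4-\frac m{2q}}\big(K^{-\kappa}+(K^m\mc M)^{1-2/q}\big).
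\]
Take $K=\max(1,\mc M^{-1/2m})$. (If $\mc M=0$, then $Sf=0$.)
\end{proof}

\subsection{Proof of Proposition~\ref{p:inverse}}
Consider the piece of $\chi_\lambda$ with amplitude $a_{X,Y}$. Its composition with $\chi_\lambda^*$ has a kernel given by an integral in $y$ with phase $d(x,y)-d(z,y)$. This phase is non-stationary unless $z$ lies near a ray from $Y$ through $X$. So, for fixed cutoffs $\zeta_Z\in C_c^\infty(Z)$,
\[
u=\sum_{X,Y}\lambda^{m/2}\int S_sf_s\,ds+O(h^\infty),\qquad f_s(\omega)=\big(\chi_\lambda^*(\zeta_Zv)\big)(\omega,s),
\]
where $S_s$ has phase $\phi_s$ and $\int\|f_s\|^2ds\le C$. By \eqref{e:kernel}, for each $\theta$-bump $\psi$ and each $x_0\in X$,
\[
S_s(\psi f_s)(x_0)=\langle v,\Phi\rangle+O(h^\infty)
\]
for a $\theta$-beam $\Phi$ focused at $x_0$. Lemma~\ref{l:sub} and Minkowski's inequality now give
\begin{equation}\label{e:glob}
\|u\|_{L^q}\le C\lambda^{\delta(q)}\mc B_{h^{1/2}}(v)^\sigma.
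\end{equation}
Part (1) follows by H\"older's inequality with $\|u\|\le C$ or with $\|u\|_{L^{p_c}}\le C\lambda^{1/p_c}$.

Next let $B$ be a ball of radius $\ell\in[h,\ell_0]$ centered at $x_B$, with $\ell_0$ small and fixed. Substitute $x=x_B+\ell y$ and absorb $e^{i\lambda\phi_s(x_B,\omega)}$ into $f_s$. After a cutoff in $y$, $S_s$ becomes an operator with frequency $\lambda\ell$ and phase
\[
\ell^{-1}\big(\phi_s(x_B+\ell y,\omega)-\phi_s(x_B,\omega)\big).
\]
These operators form an admissible family. So the same argument gives
\begin{equation}\label{e:loc}
\|u\|_{L^q(B)}\le C\lambda^{m/2}\ell^{n/q}\theta^{\frac m2+\frac mq}\mc B_\theta(v)^\sigma,\qquad\theta=(\lambda\ell)^{-1/2}.
\end{equation}

Let $\mc B$ be the supremum of the $\mc B_\theta(v)$ appearing in part (2). For $\alpha>0$ put
\[
\mc E=\{|u|>\alpha\},\qquad V=\lambda\alpha^{-p_c}.
\]
We claim that for some $\sigma'>0$,
\begin{equation}\label{e:weak}
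|\mc E|\le CV\mc B^{\sigma'}.
\end{equation}
Write $\alpha=(\lambda\vartheta)^{m/2}$, so that $V=\lambda^{-n}\vartheta^{-n-1}$. We may assume $\vartheta\le\min(\theta_*,C)$, since otherwise $\mc E$ is empty. Let $\ell=K/(\lambda\vartheta^2)$, with $K$ a large constant.

If $\ell>\ell_0$, then $\alpha\le C\lambda^{m/4}$. By \eqref{e:glob},
\[
\alpha^{p_c}|\mc E|\le\alpha^{p_c-q}\|u\|^q_{L^q}\le C\lambda\mc B^{\sigma q},
\]
which is \eqref{e:weak}.

Suppose $\ell\le\ell_0$. Partition $M$ into sets $B$ of diameter at most $\ell$, each within distance $\ell$ of boundedly many others. Let $f=\mathbf 1_{\mc E}u/|u|$. Then $\alpha|\mc E|\le|\langle v,\mc Xf\rangle|\le\|\mc Xf\|$. Expand $\|\mc Xf\|^2$ in the pieces $\mathbf 1_Bf$. For nearby pairs use the first bound in \eqref{e:known}, and for distant pairs use the third. This gives
\[
\alpha^2|\mc E|^2\le C\lambda^{2/p_c}\sum_B|\mc E\cap B|^{2-2/p_c}+C(\lambda/\ell)^{m/2}|\mc E|^2 .
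\]
Since $(\lambda/\ell)^{m/2}=K^{-m/2}\alpha^2$, the last term can be absorbed. Thus
\[
|\mc E|/V\le C\max_B\big(|\mc E\cap B|/V\big)^{1-2/p_c}.
\]
Now apply \eqref{e:loc}, in which $\theta=\vartheta/\sqrt K$ lies in $[h^{1/2},\min(1,\theta_*)]$:
\[
|\mc E\cap B|\le\alpha^{-q}\|u\|_{L^q(B)}^q\le C\ell^n\vartheta^m\mc B^{\sigma q}\le CV\mc B^{\sigma q}.
\]
This proves \eqref{e:weak}, that is, $\|u\|^{p_c}_{L^{p_c,\infty}}\le C\lambda\mc B^{\sigma'}$. Part (2) follows from the Lorentz bound in \eqref{e:known} and the inequality
\[
\|u\|_{L^{p_c}}^{p_c}\le C\|u\|_{L^{p_c,\infty}}^{p_c-2}\|u\|_{L^{p_c,2}}^2 .\qquad\qed
\]

\section{An uncertainty principle for beams}\label{s:uncertainty}

This section proves Proposition~\ref{p:overlap}.

\subsection{Localization of beams}
For a beam \eqref{e:beam}, put
\[
\iota(z,\omega)=(z,\partial_z\phi_s(z,\omega)),\qquad\mathsf v(z,\omega)=\partial_\omega\big(\phi_s(z,\omega)-\phi_s(x_0,\omega)\big)
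\]
on $Z\times\Omega$. Then $\partial_z\mathsf v$ has rank $m$, and $\mathsf v=0$ exactly when $z$ is on the ray from $(\omega,s)$ through $x_0$. Thus $\Lambda=\iota(\{\mathsf v=0\})$ lies in the flow-out of $S^*_{x_0}M$. The set $\gamma=\iota(\{\mathsf v=0,\ \omega=\omega_0\})$ lies in an orbit segment of length less than $3\tau$ through the center of $\Phi$.

\begin{lemma}\label{l:moments}
Let $c$ be the sum of a constant and a symbol supported in $\{|\xi|_g\le2\}$. Then
\[
\|\Op(c)\Phi\|\le C\|c\|_{C^N}\begin{cases}h/\theta&\text{if }c|_\Lambda=0,\\ \theta&\text{if }c|_\gamma=0.\end{cases}
\]
\end{lemma}
\begin{proof}
By stationary phase and H\"ormander's estimate, applying $\Op(c)$ replaces $b$ by $(c\circ\iota)b$, up to an error $O(h\|c\|_{C^N})$ in $L^2$.

If $c|_\Lambda=0$, then $(c\circ\iota)b=b_1\cdot\mathsf v$ with $b_1$ smooth. Since $\mathsf v$ is the $\omega$-gradient of the phase, integration by parts replaces $(b_1\cdot\mathsf v)\psi$ by $ih\operatorname{div}_\omega(b_1\psi)$. As $\|\nabla\psi\|\le C/\theta$, H\"ormander's estimate gives the first bound.

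If $c|_\gamma=0$, then $(c\circ\iota)b=b_1\cdot\mathsf v+b_2\cdot(\omega-\omega_0)$. The second bound follows because $\|(\omega-\omega_0)\psi\|\le C\theta$ and $h/\theta\le\theta$.
\end{proof}

Choose real cutoffs $\zeta_0,\zeta$ depending only on $(X,Y)$. We require that $\zeta_0=1$ near the closure of the range of $\iota$, and that $\zeta=1$ near $\bigcup_{|s|\le3\tau}\varphi_s(\supp\zeta_0)$. Let $\Sigma$ be the Fermi hyperplane $\{z_n=\text{const}\}$ through $x_0$. For small $\e_0$ and suitable supports, each geodesic issued from $\supp\zeta$ crosses $\Sigma$ transversally within time $10\tau$, and does not cross it again within time $40\tau$.

Let $(\bx,\bxi)\in T^*\Sigma$ be the position and the tangential unit momentum at the crossing, minus their values on $\gamma$. These functions are flow invariant and homogeneous of degree zero. Also $\bx=0$ on $\Lambda$ and $\bxi=0$ on $\gamma$. Call $\zeta\bx_i$ and $\zeta\bxi_i$ the \emph{observables} of $\Phi$, and give them the weights $h/\theta$ and $\theta$ respectively. By Lemma~\ref{l:moments}, an observable $a$ of weight $\alpha$ satisfies
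\begin{equation}\label{e:weight}
\|\Op(a)\Phi\|\le C\alpha .
\end{equation}

Use primes for the objects associated to a second beam $\Phi'$. At a point of $S^*M$ near which $\zeta=\zeta'\circ\varphi_{-t}=1$, the geodesic crosses $\Sigma'$ at some $\tilde\rho$, and crosses $\Sigma$ a time $s$ later, with $|s-t|\le20\tau$. The differential of the Poincar\'e map $(\bx',\bxi')\mapsto(\bx,\bxi)$ at that geodesic is
\begin{equation}\label{e:poin}
\begin{pmatrix}\tilde A&\tilde B\\ \tilde C&\tilde D\end{pmatrix}=\mathsf L\,\mc J_s(\tilde\rho)\,\mathsf L'^{-1}.
\end{equation}
Here $\mathsf L$ and $\mathsf L'$ convert Jacobi data at the crossings into section coordinates. They are bounded with bounded inverses. They are also block lower triangular, since a normal Jacobi field vanishing at the crossing does not move the crossing point. Hence the matrix \eqref{e:poin} has norm comparable to $\|\mc J_s\|$, and $\|\tilde B\|\sim\|B_s\|$. If $\tilde B=0$, then also $\|\tilde A\|\sim\|A_s\|$ and $\|\tilde D\|\sim\|D_s\|$.

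The sections carry the reduced symplectic structure. So, with the primed functions composed with $\varphi_{-t}$, the Poisson brackets
\begin{equation}\label{e:brackets}
\{\bx,\bx'\},\quad\{\bx,\bxi'\},\quad\{\bxi,\bx'\},\quad\{\bxi,\bxi'\}
\end{equation}
are, up to sign, the matrices $\tilde B,\tilde A,\tilde D,\tilde C$ in this order.

\subsection{An abstract uncertainty principle}

\begin{lemma}\label{l:unc}
Let $\mathsf A,\mathsf B$ be bounded self-adjoint operators, $\mathsf G=\frac ih[\mathsf A,\mathsf B]$ and $\mathsf G'=\frac ih[\mathsf A,\mathsf G]$. Suppose $w=\mathsf Gw_1+e$. Then for every vector $\Phi$, every $S>0$ and every $0<\e<1$,
\[
|\langle w,\Phi\rangle|\le\tfrac Sh\|w\|\|\mathsf A\Phi\|+\|\Phi\|\big(2\e^2\|w\|^2+\mc D\big)^{1/2},
\]
where
\[
\mc D=\|w\|\|e\|+\frac{\|w\|\|\mathsf Bw_1\|+\|w_1\|\|\mathsf Bw\|}{\e^2S}+S\|\mathsf G'\|\|w\|\|w_1\|.
\]
\end{lemma}
\begin{proof}
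Let $V_s=e^{-is\mathsf A/h}$. Then $V_{-s}\mathsf BV_s=\mathsf B+s\mathsf G+\mathsf R_s$ with $\|\mathsf R_s\|\le s^2\|\mathsf G'\|$. Hence
\[
sV_s\mathsf Gw_1=\mathsf BV_sw_1-V_s\mathsf Bw_1-V_s\mathsf R_sw_1 .
\]
Pairing with $w$ gives $|\langle V_sw,w\rangle|\le\mc D$ for $\e^2S\le|s|\le S$. So the average $\bar w=S^{-1}\int_0^SV_sw\,ds$ satisfies $\|\bar w\|^2\le2\e^2\|w\|^2+\mc D$. Finally, $|\langle w-\bar w,\Phi\rangle|\le\frac Sh\|w\|\|\mathsf A\Phi\|$.
\end{proof}

\subsection{Proof of Proposition~\ref{p:overlap}}
Let $\theta,\theta'$ be the apertures of $\Phi,\Phi'$. Exchanging the beams and reversing time if necessary, assume $\theta'\le\theta$. Put $w=W(t)\Phi'$. For observables $a$ of $\Phi$ and $a'$ of $\Phi'$, with weights $\alpha$ and $\alpha'$, set
\[
b=a'\circ\varphi_{-t},\qquad\mathsf A=\Op(a),\qquad\mathsf B=\Op(b).
\]
By \eqref{e:egorov}, \eqref{e:weight} and the symbol calculus,
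\begin{equation}\label{e:data}
\|\mathsf A\Phi\|\le C\alpha,\quad\|\mathsf Bw\|\le C\alpha'+Eh,\quad\mathsf G=\Op(\{a,b\})+O(Eh),\quad\|\mathsf G'\|\le E .
\end{equation}

\smallskip\noindent\emph{Step 1: one narrow beam.}
Suppose first that $\varphi_t\gamma'$ misses $\supp\zeta_0$. By \eqref{e:egorov} and Lemma~\ref{l:moments}, $\|\Op(\zeta_0)w\|\le E\theta'$ and $\|(1-\Op(\zeta_0))\Phi\|\le Ch^{1/2}$. So
\begin{equation}\label{e:miss}
|\langle w,\Phi\rangle|\le E\theta'.
\end{equation}

Otherwise $\zeta=\zeta'\circ\varphi_{-t}=1$ near $\varphi_t\gamma'$. There $a$ and $b$ are flow invariant, so $\{a,b\}$ takes a constant value $\varkappa$ on $\varphi_t\gamma'$, and $|\varkappa|\le E$. We claim that if $\varkappa\ne0$, then
\begin{equation}\label{e:narrow}
|\langle w,\Phi\rangle|\le C\Big(\frac{\alpha\alpha'}{h|\varkappa|}+\frac{E\theta'}{\varkappa^2}\Big)^{1/6},
\end{equation}
with $C$ independent of $t$.

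Call the quantity in parentheses $\e^6$. We may assume $\e<1$. Since $|\varkappa|\le E$ and we are free to enlarge $E$ in \eqref{e:narrow}, we may then assume that the error $Eh$ in \eqref{e:data} is at most $h/\theta'\le\alpha'$. Thus $\|\mathsf Bw\|\le C\alpha'$.

Lemma~\ref{l:moments}, applied to $\{a,b\}\circ\varphi_t-\varkappa$, gives $\|(\mathsf G-\varkappa)w\|\le E\theta'$. Use Lemma~\ref{l:unc} with
\[
w_1=w/\varkappa,\qquad\|e\|\le E\theta'/|\varkappa|,\qquad S=\frac{\alpha'}{|\varkappa|\e^4}.
\]
Then $S\alpha/h\le\e^2$. Since $\alpha'\le\theta'$, we also have $\mc D\le C\e^2+E\theta'\varkappa^{-2}\e^{-4}\le C\e^2$. This proves \eqref{e:narrow}.

\smallskip\noindent\emph{Step 2: proof of (1).}
As $\|\Phi\|,\|\Phi'\|\le C$, we may assume that $\beta_p(t)$ is large.

If $p<p_c$, all weights equal $h^{1/2}$. Either \eqref{e:miss} holds, or by \eqref{e:poin} some pair of observables has $|\varkappa|\ge c\beta_p(t)\ge1$. In the latter case \eqref{e:narrow} gives the result.

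If $p=p_c$ and $\theta'\le h^{1/4}$, argue in the same way using only the observables $\zeta\bx_i$ and $\zeta'\bx_j'$. For these, $\alpha\alpha'=h^2/(\theta\theta')\le h$, and the brackets are the entries of $\pm\tilde B$.

It remains to treat $p=p_c$ and $\theta\ge\theta'>h^{1/4}$. Let $a_i=\zeta\bx_i$, $b_j=(\zeta'\bx_j')\circ\varphi_{-t}$ and $\zeta_1=\zeta_0\cdot(\zeta_0'\circ\varphi_{-t})$. All the weights involved are at most $h^{3/4}$. By \eqref{e:poin} and homogeneity, $\sum_{i,j}\{a_i,b_j\}^2\ge1$ on $\supp\zeta_1$. Hence
\[
\zeta_1=\sum_{i,j}\{a_i,b_j\}\,e_{ij},\qquad e_{ij}=\frac{\zeta_1\{a_i,b_j\}}{\sum_{k,l}\{a_k,b_l\}^2},\qquad\|e_{ij}\|_{C^N}\le E .
\]
Put $\mathsf A_i=\Op(a_i)$, $\mathsf B_j=\Op(b_j)$, $\mathsf G_{ij}=\frac ih[\mathsf A_i,\mathsf B_j]$ and $w_{ij}=\Op(e_{ij})w$. Lemma~\ref{l:moments}, applied to $1-\zeta_0$ and $1-\zeta_0'$, gives
\[
\langle w,\Phi\rangle=\sum_{i,j}\langle\mathsf G_{ij}w_{ij},\Phi\rangle+O(Eh^{3/4}).
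\]
The commutators of $\mathsf B_j$ with $\Op(e_{ij})$ and $\mathsf G_{ij}$ are $O(Eh)$. So by \eqref{e:data},
\[
\|\mathsf B_jw_{ij}\|+\|\mathsf B_j\mathsf G_{ij}w_{ij}\|\le Eh^{3/4}.
\]
Lemma~\ref{l:unc} with $e=0$, $S=h^{1/2}$ and $\e=h^{1/16}$ bounds each term of the sum by $Eh^{1/16}$. This proves (1).

\smallskip\noindent\emph{Step 3: proof of (2).}
Pass to a subsequence along which the overlap is at least $\e/2$ and $(X,Y)$ is fixed. Let $\Gamma=\{\varphi_s\rho:|s|\le3\tau\}$.

If $\varphi_t\Gamma\cap\Gamma=\emptyset$, choose a symbol $c$ equal to $1$ near $\Gamma$ and to $0$ near $\varphi_t\Gamma$. Then $(1-\Op(c))\Phi_j$ and $\Op(c)W(t)\Phi_j$ are $O(\theta_j)$ by Lemma~\ref{l:moments}, which is a contradiction. So $\varphi_s\rho=\rho$ for some $s$ with $|s-t|\le6\tau$.

For large $j$ the alternative \eqref{e:miss} is impossible, so \eqref{e:narrow} applies. By uniqueness of the crossing, the matrices \eqref{e:poin} at the centers $\rho_j$ converge to the corresponding matrix for $\mc J_s(\rho)$. Suppose that an entry of the limit matrix has a value $\varkappa\ne0$. Since $t$ is fixed and $\theta_j\to0$, \eqref{e:narrow} yields
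\[
|\varkappa|\le C\e^{-6}\lim_j\alpha\alpha'/h_j .
\]
By \eqref{e:brackets}, the last limit is $1/r$ for entries of $\tilde B$, it is $1$ for entries of $\tilde A$ and $\tilde D$, and it is $r$ for entries of $\tilde C$. If $r<\infty$, this bounds $\|\mc J_s(\rho)\|$ by $Cr\e^{-6}$. If $r=\infty$, it forces $\tilde B=0$ and bounds $\tilde A$ and $\tilde D$ by $C\e^{-6}$. The comparisons following \eqref{e:poin} complete the proof.\qed

\end{document}
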